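\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\C{{\mathbb C}}
\newcommand\A{{\mathbb A}}
\newcommand\V{{\mathbb V}}
\newcommand\bO{{\mathbb O}}
\newcommand\Gm{{\mathbb G_m}}
\newcommand\Ga{{\mathbb G_a}}
\newcommand\G{{\Gamma}}
\newcommand\M{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\cG{{\mathcal G}}
\newcommand\cC{{\mathcal C}}
\newcommand\cL{{\mathcal L}}
\newcommand\cP{{\mathcal P}}
\newcommand\cT{{\mathcal T}}
\newcommand\one{{\mathbf 1}}
\newcommand\sH{{\mathsf H}}
\newcommand\DM{{\mathsf{DM}}}
\newcommand\MHM{{\mathsf{MHM}}}
\newcommand\Rep{{\mathsf{Rep}}}
\newcommand\SL{{\mathrm{SL}}}
\newcommand\GL{{\mathrm{GL}}}
\newcommand\Log{{\mathrm{Log}}}
\newcommand\un{{\mathrm{un}}}
\newcommand\betti{{\mathrm B}}
\newcommand\hodge{{\mathrm H}}
\newcommand\w{{\omega}}
\newcommand\e{{\epsilon}}
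\newcommand\Hom{\operatorname{Hom}}
\newcommand\Der{\operatorname{Der}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\cone{\operatorname{cone}}
\newcommand\id{\operatorname{id}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Relative completions and motivic monodromy]{Relative completions and motivic monodromy in genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
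The unipotent fundamental group of a punctured line is a motive by work of Deligne and Goncharov. Hain asked for a Voevodsky motive realizing the relative completion of the mapping class group of each genus, and for a motivic lift of the Johnson homomorphism. We solve both parts of this problem in genus one, where cusp forms prevent the answer from being mixed Tate.

More generally, we show that the completion of the fundamental group of a curve over a number field, relative to the monodromy of any smooth projective family, is the Hodge realization of a Hopf algebra in Voevodsky's category. No conjecture on algebraic cycles is assumed. For $\SL_2(\Z)$, this Hopf algebra is assembled by extensions from tensor products of Tate motives and summands of motives of Kuga--Sato varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M_{1,1}$ be the moduli stack of elliptic curves over $\Q$, and let $\cG_{1,1}$ be the relative completion of its fundamental group $\SL_2(\Z)$, based at the tangent vector $\partial/\partial q$. The coordinate ring of $\cG_{1,1}$ carries a limit mixed Hodge structure (MHS) \cite{hain:modular}. It underlies Brown's theory of mixed modular motives \cite{brown:MMV} and the study of universal mixed elliptic motives by Hain and Matsumoto \cite{hain:MEM}. Both works treat $\cG_{1,1}$ only through its realizations. In this paper, we construct a Voevodsky motive whose Hodge realization is $\cO(\cG_{1,1})$, and we lift its Hopf algebra structure and its geometric monodromy representations to morphisms of motives.

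\subsection{Relative completions}

Among the open problems in his survey \cite{hain:johnson}, Hain asks for a Voevodsky motive whose Hodge realization is the coordinate ring of the relative completion of the genus $g$ mapping class group. He notes that the genus zero case is due to Deligne and Goncharov \cite{DG}. There are two difficulties in going further. First, the path torsor of a relative completion is not described by the powers of the base alone, as it is in the unipotent case. Second, Voevodsky's category is not known to have a motivic $t$-structure, so one cannot pass to kernels or truncations outside of special subcategories such as that of mixed Tate motives.

Let $k \subset \C$ be a number field and $\DM(k)$ the category of Voevodsky motives over $k$ with rational coefficients. Let $Y$ be a smooth geometrically connected variety or orbifold over $k$, with a rational base point $b$, which may be tangential. A smooth projective family $f : X \to Y$ gives a representation of $\pi_1(Y(\C),b)$ on the cohomology of the fiber. Denote by $\cG$ the completion of $\pi_1(Y(\C),b)$ relative to the Zariski closure of this representation. Our main result is the following (see Theorem \ref{thm:real} and Proposition \ref{prop:acyclic}).

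\begin{bigtheorem}
\label{bthm:hopf}
There is a canonical commutative Hopf algebra $B$ in $\DM(k)$ whose Hodge realization has no cohomology in negative degrees, and whose cohomology in degree $0$ is the Hopf algebra $\cO(\cG)$ with its canonical MHS. Suppose that $Y$ is one of the following:
\begin{enumerate}
\item an affine curve or affine orbifold curve, such as a modular curve;
\item a projective curve of positive genus;
\item a genus one moduli space $\M_{1,n+\vec r}$, with $f$ the universal curve.
\end{enumerate}
Then there is no cohomology in positive degrees either, so the Hodge realization of $B$ is $\cO(\cG)$.
\end{bigtheorem}

The monodromy group is arbitrary, and its invariant tensors need not be known to be algebraic. Case (3) answers the first part of Hain's problem in genus one. In genus $g \ge 2$ the theorem identifies $\cO(\cG)$ only with the degree $0$ cohomology of a motive, and we do not remove the higher cohomology.

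The closest earlier result is due to Jacobsen \cite{jacobsen}, who lifts relative completions to Nori motives, following work of D'Addezio and Esnault \cite{DE} on variations of MHS. Those arguments are tannakian and take place in abelian categories. A Voevodsky motive determines Nori motives \cite{tubach}, so Theorem \ref{bthm:hopf} refines this lift. Unipotent fundamental groups were obtained from bar constructions in $\DM(k)$ by Levine \cite{levine:pi} and Iwanari \cite{iwanari}.

\subsection{The Johnson homomorphism}

Let $\M_{1,\vec 1}$ be the moduli space of elliptic curves $E$ with a nonzero tangent vector $\vec v$ at the origin. Its relative completion $\cG_{1,\vec 1}$ acts on the unipotent fundamental group $\pi_1^\un(E - 0,\vec v)$. The derivative of this action,
$$
\Lie \cG_{1,\vec 1} \longrightarrow \Der \Lie \pi_1^\un(E-0,\vec v),
$$
is the {\em geometric Johnson homomorphism} of genus one \cite{hain:johnson}. The next result answers the second part of Hain's problem in this genus. It is a special case of Theorem \ref{thm:johnson}.

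\begin{bigtheorem}
\label{bthm:johnson}
Let $b$ be a rational or tangential base point of $\M_{1,\vec 1}$, and let $B$ be the motive of $\cO(\cG_{1,\vec 1})$. There is a commutative Hopf algebra $\Pi_b$ in the category of $B$-comodules in $\DM(\Q)$ whose Hodge realization is the coordinate ring of $\pi_1^\un(E_b - 0,\vec v)$. The coaction
$$
\Pi_b \longrightarrow \Pi_b \otimes B
$$
realizes to the monodromy action of $\cG_{1,\vec 1}$.
\end{bigtheorem}

\subsection{Mixed modular motives}

Brown's mixed modular motives are the objects of a category of realizations generated by $\cO(\cG_{1,1})$. They are expected to come from iterated extensions of motives of modular forms \cite{brown:MMV,brown:ihara}. For $n \ge 1$, the motive of the $n$th fiber power of the universal elliptic curve has a summand which, after a shift, realizes to $H^1(\M_{1,1},\Sym^n R^1f_\ast\Q)$. Denote this shifted summand by $M_n$. In \S\ref{sec:modular} we prove the following.

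\begin{bigtheorem}
\label{bthm:modular}
Every finite dimensional subspace of $\cO(\cG_{1,1})$ lies in a sub-MHS which is the Hodge realization of a geometric motive $N$ over $\Q$. The inclusion is induced by a morphism $N \to B$, and $N$ is a finite iterated extension of Tate twists of tensor products of the motives $M_n$.
\end{bigtheorem}

\subsection{Outline}

Sections 2 and 3 fix conventions and state the facts about motives that we use. Section 4 recalls relative completion and proves the vanishing statement behind cases (1)--(3) of Theorem \ref{bthm:hopf}.

In Section 5, we construct an algebra $A$ over $Y$ that trivializes the motive of the family. A bar construction on the cohomology of $A$ then gives a motivic path torsor $\cP$, whose fiber at $b$ is $B$. The model for this is the bar construction on cochains with coefficients in the coordinate ring of the monodromy group, used by Hain \cite{hain:malcev}, Katzarkov--Pantev--To\"en \cite{KPT}, and Pridham \cite{pridham}. The passage from the right adjoint of a fiber functor to a Hopf algebra follows Ayoub \cite{ayoub:hopf}. The point of our argument is that $\cP$ does not depend on $A$. We may therefore take an algebra $A$ defined by universal formulas, without ever cutting out the monodromy group by cycles.

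Section 6 computes the realizations of $\cP$ and completes the proof of Theorem \ref{bthm:hopf}. Theorems \ref{bthm:johnson} and \ref{bthm:modular} are proved in Sections 7 and 8. Appendix A recalls Hopf algebras in symmetric monoidal $\infty$-categories, and Appendix B lists the notation.

\section{Notation and conventions}

Fix a number field $k$ with an embedding in $\C$. By a {\em base} we mean a geometrically connected quotient stack $Y = [Y'/\Delta]$, where $Y'$ is a smooth quasi-projective $k$-scheme and $\Delta$ is a finite group. The structure map is always $p : Y \to \Spec k$. We call $Y$ an affine orbifold curve if $Y'$ is affine of dimension one. Fundamental groups and cohomology of $Y$ are those of the orbifold $Y(\C)$.

For $n + r \ge 1$, the stack $\M_{1,n+\vec r}$ classifies genus one curves with $n+r$ distinct marked points, the last $r$ of which carry a nonzero tangent vector. It is a base, as one sees by adding a level $3$ structure.

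Categories of motives and derived categories are regarded as stable symmetric monoidal $\infty$-categories \cite{lurie:HA}, with unit $\one$. Tensor products and colimits are derived. An {\em algebra} is a commutative algebra object, and $\Sym M$ is the free algebra on $M$. Coefficients are rational, so symmetric and exterior powers are direct summands of tensor powers. A {\em localizing} subcategory is a full stable subcategory closed under colimits. A filtered union of finite dimensional MHS will also be called a MHS.

\section{Review of Voevodsky motives}

\subsection{Motives over a base}

For a $k$-variety $S$, let $\DM(S)$ be the category of motives over $S$ with rational coefficients, with its six operations \cite{ayoub:six,CD}. For a base $Y = [Y'/\Delta]$, let $\DM(Y)$ be the category of $\Delta$-equivariant objects of $\DM(Y')$. The right adjoint $p_\ast$ of $p^\ast$ is the $\Delta$-invariant summand of the direct image from $Y'$.

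The category $\DM(k)$ is generated by its compact objects. These are the {\em geometric} motives, and they are exactly the dualizable objects. The functor $p_\ast$ preserves colimits and compact objects. It follows that the projection formula
\begin{equation}
\label{eqn:proj}
p_\ast M \otimes W \simeq p_\ast(M \otimes p^\ast W),
\end{equation}
which is formal for dualizable $W$, holds for all $W$ in $\DM(k)$. If $f : X \to Y$ is smooth and projective, then $f_\ast\one$ is dualizable.

\subsection{Hodge and Betti realizations}

Tubach \cite{tubach} constructs symmetric monoidal functors
$$
\rho_\hodge : \DM(S) \longrightarrow \Ind D^b\MHM(S_\C)
$$
to the ind-completed derived categories of mixed Hodge modules. They preserve colimits and commute with inverse and direct images. Forgetting the Hodge structure gives the Betti realization
$$
\rho_\betti : \DM(S) \longrightarrow \Ind D^b_c(S(\C),\Q),
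$$
which has the same properties. Both extend to bases by passing to equivariant objects. On a smooth variety, a mixed Hodge module whose underlying perverse sheaf is a shifted local system is the same as an admissible variation of MHS \cite[Thm 3.27]{saito}.

\subsection{Tangential base points}
\label{sec:bp}

A {\em tangential base point} $b$ of $Y$ consists of a smooth curve $T$ over $k$, an \'etale map $t : T \to \A^1$ whose zero fiber is one rational point $0$, and a morphism $\beta : T - 0 \to Y$.

Let $\Log$ be the logarithm algebra in $\DM(\Gm)$. It is a filtered colimit of iterated extensions of constant Tate motives. Set
$$
\cL = \varinjlim_n\, (e_n)_\ast \Log,
$$
where $e_n$ is the $n$th power map and the integers are ordered by divisibility. For a function $w : U \to \A^1$, let $i$ be the inclusion of the zero fiber and $j$ that of its complement. The motivic nearby cycle functor is the lax symmetric monoidal functor
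\begin{equation}
\label{eqn:psi}
\Psi_w(M) = i^\ast j_\ast(M \otimes w^\ast\cL).
\end{equation}
It preserves colimits. We use the following results of Ayoub \cite[Ch.~3]{ayoub:six}; see \cite{ayoub:anabel} for their $\infty$-categorical form.

\begin{theorem}[Ayoub]
\label{thm:ayoub}
If $w$ is smooth, the unit $\one \to \Psi_w(\one)$ is an equivalence. For $t : T \to \A^1$ as above, $\Psi_t : \DM(T-0) \to \DM(k)$ is symmetric monoidal.
\end{theorem}

Define the {\em fiber functor} $\w : \DM(Y) \to \DM(k)$ to be $\Psi_t\beta^\ast$ if $b$ is tangential and $b^\ast$ if $b \in Y(k)$. In both cases $\w$ is symmetric monoidal, preserves colimits, and satisfies $\w p^\ast \simeq \id$.

The same formulas define functors on the Hodge and Betti categories, which we also denote by $\w$. They are compatible with realization, since they involve only tensor products, inverse images, and direct images. In the realizations, \eqref{eqn:psi} is the usual description of nearby cycles by logarithm sheaves \cite{beilinson,saito}. Thus $\w$ takes a local system with quasi-unipotent monodromy around $0$ to its fiber at $\partial/\partial t$, and it takes an admissible variation to its limit MHS.

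\begin{example}
\label{ex:tate}
The curve $y^2 + xy = x^3 - t$ has discriminant $t - 432t^2$ and $j$-invariant $(t - 432t^2)^{-1}$. It has split multiplicative reduction at $t = 0$, with Tate parameter $q = t + O(t^2)$. With $T = \A^1 - \{1/432\}$, it defines the base point $\partial/\partial q$ of $\M_{1,1}$. The differential $dx/(2y+x)$ lifts it to $\M_{1,\vec 1}$.
\end{example}

\section{Relative completion}

\subsection{Definition}

Fix a base $Y$, a base point $b$, and a smooth projective morphism $f : X \to Y$. Set $\G = \pi_1(Y,b)$. Let $G$ be the Zariski closure of the image of $\G$ in the automorphisms of the fiber of $\bigoplus_i R^if_\ast\Q$. By theorems of Deligne \cite{deligne:deg,deligne:hodge}, the group $G$ is reductive and
\begin{equation}
\label{eqn:deligne}
Rf_\ast\Q \simeq \bigoplus_i R^if_\ast\Q[-i].
\end{equation}

The {\em relative completion} $\cG$ is the tannakian group of the category of finite dimensional $\Q\G$-modules that are iterated extensions of algebraic representations of $G$. We regard $\Rep(\cG)$ as a category of local systems on $Y$. It is closed under subquotients and extensions, and its objects have quasi-unipotent local monodromy.

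Let $\bO$ be the ind-local system with fiber $\cO(\cG)$, on which $\G$ acts by $(\gamma h)(x) = h(\gamma^{-1}x)$. Let $\V$ be an object of $\Rep(\cG)$ with fiber $V_b$. The sections of $\V \otimes \bO$ are the functions $x \mapsto xv$ on $\cG$ with $v \in V_b$. Since $\Rep(\cG)$ is closed under extensions and $\cO(\cG)$ is an injective $\cG$-module,
\begin{equation}
\label{eqn:low}
H^0(Y,\V \otimes \bO) = V_b \quad\text{and}\quad H^1(Y,\V\otimes\bO) = 0.
\end{equation}
The first identification is evaluation at $1 \in \cG$.

\subsection{The canonical MHS}

\begin{definition}
\label{def:canonical}
A MHS on $\cO(\cG)$ is {\em canonical} if the coaction $V_b \to V_b \otimes \cO(\cG)$ is a morphism of MHS for every admissible variation $\V$ whose local system lies in $\Rep(\cG)$.
\end{definition}

The MHS constructed by Hain \cite{hain:malcev} has this property \cite{hain:modular,hain:db}, and so do its limits at tangential base points. We will see in Theorem \ref{thm:real} that there is exactly one canonical MHS.

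\subsection{Acyclic bases}

Call the pair $(Y,f)$ {\em acyclic} if $H^i(Y,\bO) = 0$ for all $i > 0$. The same vanishing then holds for each $\V \otimes \bO$, which is a sum of copies of $\bO$.

\begin{lemma}
\label{lem:ext}
Let $1 \to F \to \G' \to \G \to 1$ be an extension with $F$ free of finite rank. Let $\cG'$ be the completion of $\G'$ relative to $\G' \to \G \to G(\Q)$. If the unipotent completion $F^\un$ injects into $\cG'$, then
$$
H^\bullet(\G',\cO(\cG')) \cong H^\bullet(\G,\cO(\cG)).
$$
\end{lemma}

\begin{proof}
The representations of $\cG'$ on which $F$ acts trivially are those of $\cG$. So $F^\un$ is a normal subgroup of $\cG'$ with quotient $\cG$, and $\cO(\cG')$ is an injective $F^\un$-module with invariants $\cO(\cG)$. The cohomology of $F$ agrees with that of $F^\un$ in degrees $0$ and $1$ and vanishes in higher degrees. Now apply the Hochschild--Serre spectral sequence.
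\end{proof}

\begin{prop}
\label{prop:acyclic}
The pair $(Y,f)$ is acyclic in each of the three cases of Theorem \ref{bthm:hopf}.
\end{prop}

\begin{proof}
An affine orbifold curve has no rational cohomology above degree $1$, so case (1) follows from \eqref{eqn:low}.

In case (2), Poincar\'e duality identifies $H^2(Y,\bO)$ with the coinvariants of $\G$ on $\cO(\cG)$. These are also the coinvariants of $\cG$. A nonzero class in $H^1(Y,\Q)$ gives a surjection $\cG \to \Ga$. It splits, since the unipotent part of any element with nonzero image generates a complement to the kernel. Thus $\cO(\cG)$ is a sum of copies of $\cO(\Ga)$ as a $\Ga$-module. Differentiation is surjective on $\cO(\Ga)$, so the coinvariants vanish.

In case (3), the moduli spaces are aspherical orbifolds, and $\M_{1,1}$ is covered by case (1). Each of the others is obtained from it by adding points and then tangent vectors, one at a time. It suffices to check the hypothesis of Lemma \ref{lem:ext} at each step.

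When a point is added, $F$ is the fundamental group of a punctured elliptic curve $E$, so it is free of rank at least $2$. The $\G'$-module $H_1(F,\Q)$ is an extension of $H_1(E,\Q)$ by a trivial module. Hence the conjugation action of $\G'$ on $\Lie F^\un$ factors through $\cG'$. Since $F^\un$ has trivial center, it injects into $\cG'$.

When a tangent vector is added, $F \cong \Z$ is the fundamental group of the fiber $\Gm$. The discriminant of $E$, computed with the differential dual to this vector, is a unit on the moduli space. It is homogeneous of degree $12$ on the fiber. It therefore gives a homomorphism $\G' \to \Z$ that is injective on $F$, and so a homomorphism $\cG' \to \Ga$ that is injective on $F^\un$.
\end{proof}

\section{The motivic path torsor}
\label{sec:torsor}

Set $K = f_\ast\one$. Let $\cC$ be the localizing subcategory of $\DM(Y)$ generated by the objects
\begin{equation}
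\label{eqn:gens}
K^{\otimes m} \otimes (K^\vee)^{\otimes n} \otimes p^\ast W,
\end{equation}
where $m,n \ge 0$ and $W$ is a geometric motive over $k$. It is closed under tensor products and direct summands. Hence it is closed under $\Sym$ and under relative tensor products.

\subsection{Frame algebras}

If $A$ is an algebra in $\DM(Y)$, call an $A$-module {\em constant} if it is equivalent to $p^\ast W \otimes A$ for some geometric motive $W$. Constant modules are closed under tensor products and duals over $A$.

\begin{definition}
A {\em frame algebra} is an algebra $A$ in $\cC$, together with an algebra map $\w A \to \one$, such that the $A$-module $K \otimes A$ is constant.
\end{definition}

\begin{lemma}
\label{lem:frame}
Frame algebras exist.
\end{lemma}

\begin{proof}
Set $L = p^\ast\w K$. The motive $\w K$ is dualizable, hence geometric. For dualizable objects $M$ and $N$, write $[M,N] = M \otimes N^\vee$. For any algebra $S$, an algebra map $\Sym[M,N] \to S$ is the same as an $S$-linear map $M \otimes S \to N \otimes S$. In particular, over
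$$
S = \Sym\big([K,L] \oplus [L,K]\big)
$$
there are tautological maps $\phi : K \otimes S \to L \otimes S$ and $\psi : L \otimes S \to K \otimes S$.

Let $S' = \Sym([K,K] \oplus [L,L])$. The pair $(\psi\phi,\phi\psi)$ defines an algebra map $S' \to S$, and the pair $(\id_K,\id_L)$ defines an algebra map $S' \to \one$. Set
$$
A = S \otimes_{S'} \one.
$$
This algebra lies in $\cC$. Over $A$, both composites of $\phi$ and $\psi$ are homotopic to the identity, so $K \otimes A \simeq L \otimes A$.

Finally, $\w L = \w K$, so there is an algebra map $\w S \to \one$ that takes both $\phi$ and $\psi$ to the identity of $\w K$. Its restriction to $\w S'$ classifies the pair of identity maps. It therefore extends to the pushout $\w A$.
\end{proof}

\subsection{The path algebra}

Fix a frame algebra $A$ and set $R = p_\ast A$. This is an algebra in $\DM(k)$. The counit $p^\ast R \to A$ is an algebra map, and applying $\w$ to it gives an augmentation $R \to \w A \to \one$. Define
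\begin{equation}
\label{eqn:P}
\cP = A \otimes_{p^\ast R} \one
\quad\text{and}\quad
B = \w\cP = \w A \otimes_R \one.
\end{equation}
Then $\cP$ is an algebra in $\cC$, and $\w A \to \one$ induces an algebra map $\e : B \to \one$.

\begin{lemma}
\label{lem:unit}
The unit $\one \to p_\ast\cP$ is an equivalence.
\end{lemma}

\begin{proof}
The algebra $\cP$ is the colimit of the simplicial bar construction with terms $A \otimes p^\ast R^{\otimes s}$. Since $p_\ast$ preserves colimits, \eqref{eqn:proj} gives $p_\ast\cP \simeq R \otimes_R \one \simeq \one$, compatibly with units.
\end{proof}

Define a lax symmetric monoidal functor $\Phi : \cC \to \DM(k)$ by $\Phi(M) = p_\ast(M \otimes \cP)$. The counit $p^\ast\Phi(M) \to M \otimes \cP$ gives two natural maps:
\begin{align*}
\kappa_M &: p^\ast\Phi(M) \otimes \cP \longrightarrow M \otimes \cP, \\
\theta_M &: \Phi(M) \longrightarrow \w M \otimes B \xrightarrow{\ \id\otimes\e\ } \w M.
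\end{align*}
The first is its $\cP$-linear extension. The second begins with its image under $\w$.

\begin{prop}
\label{prop:key}
For every $M$ in $\cC$, the maps $\kappa_M$ and $\theta_M$ are equivalences. The functor $\Phi$ is symmetric monoidal.
\end{prop}

\begin{proof}
For any $\cP$-module $N$, the counit gives natural maps
$$
p^\ast p_\ast N \otimes \cP \to N \quad\text{and}\quad p_\ast N \to \w N \otimes_B \one.
$$
For $N = M \otimes \cP$ these are $\kappa_M$ and $\theta_M$. If $N = p^\ast W \otimes \cP$, then $p_\ast N \simeq W$ by \eqref{eqn:proj} and Lemma \ref{lem:unit}, and under this identification both maps are the identity. So both are equivalences for every constant module.

Since $\cP$ is an $A$-algebra, $K \otimes \cP$ is constant. Hence $M \otimes \cP$ is constant for each generator $M$ in \eqref{eqn:gens}. All the functors involved preserve colimits, which proves the first claim. The second follows because $\theta$ is a monoidal natural transformation and $\w$ is symmetric monoidal.
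\end{proof}

\begin{cor}
\label{cor:unique}
The algebra $\cP$ is the value at $\one$ of the right adjoint of $\w : \cC \to \DM(k)$. In particular, $(\cP,\e)$ is independent of the frame algebra.
\end{cor}

\begin{proof}
We must show that $u \mapsto \e\circ\w(u)$ is an equivalence from the spectrum of maps $M \to \cP$ to the spectrum of maps $\w M \to \one$. When $M$ is one of the dualizable generators \eqref{eqn:gens}, this map is induced by $\theta_{M^\vee}$. The general case follows by taking colimits in $M$. The resulting equivalence respects the algebra structures because $\e$ is an algebra map.
\end{proof}

\subsection{The Hopf algebra structure}

For $M$ in $\cC$, define cosimplicial objects
\begin{equation}
\label{eqn:cosimp}
B^m = p_\ast\big(\cP^{\otimes(m+1)}\big) \quad\text{and}\quad M^m = p_\ast\big(M \otimes \cP^{\otimes(m+1)}\big).
\end{equation}
The copies of $\cP$ are indexed by $[m] = \{0,\dots,m\}$. The cofaces insert units and the codegeneracies multiply. The map $\theta$, applied with the $0$th copy of $\cP$, identifies $B^1$ with $B$ and $M^0$ with $\w M$.

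\begin{theorem}
\label{thm:hopf}
The cosimplicial algebra $B^\bullet$ makes $B$ a commutative Hopf algebra in $\DM(k)$. The assignment $M \mapsto M^\bullet$ lifts $\w$ to a symmetric monoidal functor from $\cC$ to $B$-comodules.
\end{theorem}

\begin{proof}
We verify the conditions of Appendix \ref{sec:hopf}. Lemma \ref{lem:unit} gives $B^0 \simeq \one$. Suppose $[m] = I \cup J$ with $I \cap J = \{s\}$. Use the $s$th copy of $\cP$ as the one in the definition of $\Phi$. Then $B^I \otimes B^J \to B^m$ is the structure map
$$
\Phi\big(\cP^{\otimes(I - s)}\big) \otimes \Phi\big(\cP^{\otimes(J-s)}\big) \longrightarrow \Phi\big(\cP^{\otimes([m]-s)}\big).
$$
It is an equivalence by Proposition \ref{prop:key}, because $\cP$ lies in $\cC$. In the same way, the map $M^0 \otimes B^m \to M^m$ given by any vertex of $[m]$ is the equivalence $\Phi(M) \otimes \Phi(\cP^{\otimes m}) \to \Phi(M \otimes \cP^{\otimes m})$. So $M^\bullet$ is a comodule. The lax symmetric monoidal functor $M \mapsto M^\bullet$ is symmetric monoidal, as this can be checked in cosimplicial degree $0$.
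\end{proof}

\begin{example}
\label{ex:unip}
If $f$ is the identity, then $\cG$ is the unipotent completion of $\G$, and we may take $A = \one$. Then $R = p_\ast\one$, and \eqref{eqn:proj} identifies $B^m$ with the tensor product over $R$ of $m+1$ copies of $\one$. Thus $B = \one\otimes_R\one$ is the bar construction with its usual coproduct.
\end{example}

\section{Realizations of the path torsor}
\label{sec:real}

\subsection{The Betti realization}

Let $\cT \subset D^b_c(Y(\C),\Q)$ be the full subcategory of complexes whose cohomology sheaves lie in $\Rep(\cG)$. It has a bounded $t$-structure with heart $\Rep(\cG)$. This extends to a $t$-structure on $\Ind\cT$, for which the tensor product and $\w$ are exact. An object $C$ of $\Ind\cT$ lies in degrees $\ge 1$ exactly when $\Hom(\V[j],C) = 0$ for all $\V$ in $\Rep(\cG)$ and all $j \ge 0$.

Since $G$ is reductive, each of its irreducible representations is a summand of a tensor product of copies of its defining representation and the dual. By \eqref{eqn:deligne}, the realizations of the objects \eqref{eqn:gens} therefore generate $\cT$ as a thick subcategory. In particular, $\rho_\betti$ maps $\cC$ into $\Ind\cT$. Set $P = \rho_\betti\cP$.

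\begin{prop}
\label{prop:betti}
The complex $P$ has no cohomology in negative degrees. There is an isomorphism of algebras $\bO \cong H^0(P)$ under which $\e$ is evaluation at $1 \in \cG$. If $(Y,f)$ is acyclic, then $P \simeq \bO$.
\end{prop}

\begin{proof}
The formula for $\theta$ defines a natural map
\begin{equation}
\label{eqn:thetaB}
\theta_M : R\G(Y,M \otimes P) \longrightarrow \w M
\end{equation}
for every $M$ in $\cT$. Realization commutes with $p_\ast$ and $\w$, so Proposition \ref{prop:key} shows that this is an equivalence on a set of generators of $\cT$. It is then an equivalence on all of $\cT$. Dualizing and taking colimits as in Corollary \ref{cor:unique}, we find that composition with $\e$ gives a bijection
\begin{equation}
\label{eqn:rep}
\Hom(M,P) \cong \Hom(\w M,\Q)
\end{equation}
for every $M$ in $\Ind\cT$.

Let $u : \bO \to P$ correspond to evaluation at $1$. Both evaluation at $1$ and $\e$ are algebra maps, so \eqref{eqn:rep}, applied to $\Q$ and to $\bO\otimes\bO$, shows that $u$ preserves units and products. Let $C$ be the cone of $u$, and let $\V$ be an object of $\Rep(\cG)$. By \eqref{eqn:thetaB}, the group $H^i(Y,\V\otimes P)$ is $V_b$ for $i = 0$ and vanishes otherwise. By \eqref{eqn:low}, the map $u$ induces an isomorphism on $H^0(Y,\V\otimes -)$. The long exact sequence and \eqref{eqn:low} give
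$$
H^i(Y,\V \otimes C) \cong
\begin{cases}
0 & i \le 0, \\
H^{i+1}(Y,\V\otimes\bO) & i \ge 1.
\end{cases}
$$
The first line says that $C$ lies in degrees $\ge 1$, which proves the first two claims. If $(Y,f)$ is acyclic, then $C$ receives no nonzero map from any object of $\cT$, so $C = 0$.
\end{proof}

\subsection{The Hodge realization}

\begin{theorem}
\label{thm:real}
The complex $\rho_\hodge B$ has no cohomology in negative degrees, and none in positive degrees if $(Y,f)$ is acyclic. Moreover:
\begin{enumerate}
\item $H^0(\rho_\hodge B)$ is the Hopf algebra $\cO(\cG)$, and its MHS is the unique canonical one;
\item if $M$ is an object of $\cC$ whose realization is concentrated in degree $0$, then the coaction of $B$ on $\w M$ induces the monodromy action of $\cG$ on the fiber of $\rho_\hodge M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\cT_\hodge$ be the category of bounded complexes of mixed Hodge modules whose underlying complex lies in $\cT$. Then $\rho_\hodge$ maps $\cC$ into $\Ind\cT_\hodge$. The cohomology objects of a complex in $\Ind\cT_\hodge$ are filtered unions of admissible variations, and they vanish when their underlying local systems do. Since $B = \w\cP$, the vanishing claims follow from Proposition \ref{prop:betti}. We also see that $\bO$ underlies a filtered union of admissible variations, namely $H^0(\rho_\hodge\cP)$. Its fiber at $b$ is $H^0(\rho_\hodge B)$, and evaluation at $1$ is a morphism of MHS on this fiber.

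By Proposition \ref{prop:betti} and \eqref{eqn:cosimp},
$$
H^0(\rho_\betti B^m) = H^0\big(Y,\bO^{\otimes(m+1)}\big) = \cO(\cG\backslash\cG^{m+1}).
$$
In the coordinates $x_0^{-1}x_1,\dots,x_{m-1}^{-1}x_m$, the simplicial scheme $\cG\backslash\cG^{\bullet+1}$ is the nerve of $\cG$. This identifies the Hopf algebra structure. For $M$ as in (2), the group $H^0(\rho_\betti M^m)$ consists of the equivariant functions from $\cG^{m+1}$ to the fiber of $\rho_\betti M$. A vector $v$ of the fiber has cofaces $x_0v$ and $x_1v = x_0(x_0^{-1}x_1)v$. So the coaction takes $v$ to the function $x \mapsto xv$, which proves (2).

Next let $\V$ be an admissible variation whose local system lies in $\Rep(\cG)$. The counit of $(p^\ast,p_\ast)$ and $\e$ give morphisms of MHS
$$
V_b \xleftarrow{\ \theta\ } H^0(Y,\V\otimes\rho_\hodge\cP) \longrightarrow V_b \otimes H^0(\rho_\hodge B).
$$
The left map is bijective by \eqref{eqn:thetaB}, and the composite from left to right is the coaction. Hence our MHS is canonical.

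Finally, let $\cO'$ denote $\cO(\cG)$ with any canonical MHS. Apply Definition \ref{def:canonical} to the finite rank subvariations of $H^0(\rho_\hodge\cP)$. This shows that the composite
$$
H^0(\rho_\hodge B) \longrightarrow H^0(\rho_\hodge B) \otimes \cO' \xrightarrow{\ \e\otimes\id\ } \cO'
$$
is a morphism of MHS. It takes $h$ to $x \mapsto h(x^{-1})$, so it is the antipode. Taking $\cO' = H^0(\rho_\hodge B)$ shows that the antipode is an automorphism of our MHS. For general $\cO'$, the identity $H^0(\rho_\hodge B) \to \cO'$ is therefore a morphism of MHS, hence an isomorphism.
\end{proof}

Theorem \ref{bthm:hopf} follows from Theorems \ref{thm:hopf} and \ref{thm:real}, Corollary \ref{cor:unique}, and Proposition \ref{prop:acyclic}.

\begin{remark}
\label{rem:complex}
The arguments of \S\ref{sec:torsor} can be carried out in the Hodge or Betti category in place of $\DM$. Read in this way, Theorem \ref{thm:real} applies to complex varieties with complex base points.
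\end{remark}

\section{The motivic Johnson homomorphism}

Suppose now that $f : X \to Y$ is a family of geometrically connected curves. Let $D \subset X$ be a finite union of disjoint sections, assumed nonempty if the genus is $0$. Write $c : C \to Y$ for the restriction of $f$ to $C = X - D$. Fix a base point of the fibers of one of the following two kinds:
\begin{enumerate}
\item a section $s$ of $c$;
\item a component $s$ of $D$ and a function $w$ on a neighborhood $U$ of $s$, such that $(w,f) : U \to \A^1 \times Y$ is \'etale and $w^{-1}(0) = U \cap D = s(Y)$.
\end{enumerate}
In the second case the base point $s_y$ of the fiber $C_y$ is the tangent vector $\partial/\partial w$.

The rings $\cO(\pi_1^\un(C_y,s_y))$ form an ind-local system on $Y$. We write $\cO(\pi_1^\un(C_b,s_b))$ for its fiber at $b$, with the limit MHS if $b$ is tangential.

\begin{theorem}
\label{thm:johnson}
There is a commutative Hopf algebra $\Pi_b$ in the category of $B$-comodules in $\DM(k)$ whose Hodge realization is $\cO(\pi_1^\un(C_b,s_b))$, placed in degree $0$. On cohomology in degree $0$, its coaction is the monodromy action of $\cG$.
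\end{theorem}

\begin{proof}
Localization and purity give a cofiber sequence
$$
\bigoplus \one(-1)[-2] \longrightarrow f_\ast\one \longrightarrow c_\ast\one,
$$
with one summand for each section in $D$. So the algebra $c_\ast\one$ lies in $\cC$. The base point gives it an augmentation. In the first case this is restriction along $s$. In the second, it is restriction to $U - s(Y)$ followed by the natural map to $i^\ast j_\ast w^\ast\cL = \Psi_w(\one)$, which is $\one$ by Theorem \ref{thm:ayoub}.

Let $\Pi^m$ be the tensor product over $c_\ast\one$ of $m+1$ copies of $\one$. These form a commutative Hopf algebra in $\cC$, with underlying algebra
$$
\Pi = \one \otimes_{c_\ast\one} \one.
$$
By Theorem \ref{thm:hopf}, $\Pi_b := \w\Pi$ is a commutative Hopf algebra in $B$-comodules.

The family of pointed curves is topologically locally trivial. Hence the realization of $c_\ast\one$ and its augmentation commute with restriction to each $y \in Y(\C)$. The fiber of $\rho_\hodge\Pi$ at $y$ is then the Hopf algebra of Example \ref{ex:unip} for the curve $C_y$. This curve is affine or has positive genus. By Proposition \ref{prop:acyclic} and Remark \ref{rem:complex}, the fiber is $\cO(\pi_1^\un(C_y,s_y))$ in degree $0$, with its canonical MHS. The underlying identification is determined by the topological universal property \eqref{eqn:rep}, so it commutes with parallel transport. Thus $\rho_\hodge\Pi$ is the variation formed by these rings. Both claims now follow by applying $\w$ and Theorem \ref{thm:real}(2).
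\end{proof}

\begin{proof}[Proof of Theorem \ref{bthm:johnson}]
We have $\M_{1,\vec 1} = \Spec\Q[u,v,(u^3-27v^2)^{-1}]$. The universal curve is $y^2 = 4x^3 - ux - v$, and the tangent vector is dual to $dx/y$. Take $D$ to be the zero section, $U$ the complement of the affine locus $xy = 0$, and $w = -2x/y$. Then $w$ vanishes on $U$ only along $D$, where $dw = dx/y$. After shrinking $U$, the map $(w,f)$ is \'etale, and Theorem \ref{thm:johnson} applies. By Proposition \ref{prop:acyclic}, the realizations of $B$ and $\Pi_b$ are both concentrated in degree $0$.
\end{proof}

\section{Motives of modular groups}
\label{sec:modular}

In this section, $Y$ is an affine orbifold curve and $f : X \to Y$ is a non-isotrivial elliptic curve, so $G = \SL_2$. Corollary \ref{cor:unique} lets us compute $B$ with any frame algebra. We choose a small one.

\subsection{The algebra of unimodular frames}

By Deninger--Murre \cite{DM} and K\"unnemann \cite{kunnemann},
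$$
K \simeq \one \oplus \sH[-1] \oplus \one(-1)[-2],
$$
where $\sH$ realizes to $R^1f_\ast\Q$. The cup product is a perfect pairing on $\sH$ that identifies $\Lambda^2\sH$ with $\one(-1)$, and $\Lambda^3\sH = 0$. The motive $V = \w\sH$ has the same properties.

Set $S = \Sym(\sH \otimes p^\ast V^\vee)$, and let $\phi : \sH \otimes S \to p^\ast V \otimes S$ be the tautological map. Under the cup product identifications, $\Lambda^2\phi$ is multiplication by an element $\delta : \one \to S$ of degree $2$. Let
$$
A = S \otimes_{\Sym\one} \one,
$$
where the generator of $\Sym\one$ maps to $\delta$ in $S$ and to $1$ in $\one$.

\begin{lemma}
\label{lem:sl2}
The algebra $A$ is a frame algebra, and as an object of $\DM(Y)$,
$$
A \simeq \bigoplus_{n \ge 0} \Sym^n\sH \otimes p^\ast\Sym^nV^\vee.
$$
\end{lemma}

\begin{proof}
Over $A$, the map $\phi$ preserves the perfect pairings, so its adjoint is a left inverse. Write $p^\ast V \otimes A \simeq (\sH \otimes A) \oplus N$. Then $\Lambda^2\sH \otimes N$ is a summand of $p^\ast\Lambda^3V \otimes A = 0$. Hence $N = 0$ and $K \otimes A$ is constant. Evaluation $V \otimes V^\vee \to \one$ defines an algebra map $\w S \to \one$ that takes $\phi$ to the identity and $\delta$ to $1$. It extends to $\w A$.

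The object $A$ is the cone of $\delta - 1$ on $S$. It therefore suffices to show that multiplication by powers of $\delta$ gives an equivalence
$$
\bigoplus_{n + 2j = m} \Sym^n\sH \otimes p^\ast\Sym^nV^\vee \longrightarrow \Sym^m(\sH \otimes p^\ast V^\vee)
$$
for each $m$. With $\delta$ read as the inclusion of the tensor product of the two exterior squares, this is the Cauchy decomposition for polynomial representations of $\GL_2 \times \GL_2$. By Schur--Weyl duality, those representations form the universal idempotent complete $\Q$-linear symmetric monoidal category on two objects with vanishing third exterior power. So the decomposition holds for $\sH$ and $p^\ast V^\vee$.
\end{proof}

\subsection{The bar filtration}

Define geometric motives
$$
M_0 = \cone(\one \to p_\ast\one)[1] \quad\text{and}\quad M_n = p_\ast(\Sym^n\sH)[1] \quad (n \ge 1).
$$
The realization of $M_n$ is $H^1(Y,\Sym^nR^1f_\ast\Q)$, placed in degree $0$.

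\begin{prop}
\label{prop:filt}
The motive $B$ is the colimit of a sequence $0 = F_{-1} \to F_0 \to F_1 \to \cdots$ whose successive cones are
$$
\Gr_s \simeq \Big(\bigoplus_{n \ge 0}\Sym^nV \otimes \Sym^nV^\vee\Big) \otimes \Big(\bigoplus_{n\ge0} M_n \otimes \Sym^nV^\vee\Big)^{\otimes s}.
$$
The realization of each $F_s$ is concentrated in degree $0$ and injects into $\cO(\cG)$.
\end{prop}

\begin{proof}
Take the skeletal filtration of the bar construction computing $B = \w A \otimes_R \one$. Its $s$th cone is the $s$th normalized term shifted by $s$ \cite[\S1.2.4]{lurie:HA}, that is,
$$
\w A \otimes \big(\cone(\one \to R)[1]\big)^{\otimes s}.
$$
The formula follows from Lemma \ref{lem:sl2} and \eqref{eqn:proj}. Each $\Gr_s$ realizes in degree $0$, so the long exact sequences give the last claim.
\end{proof}

Call a morphism $N \to F_s$ {\em cellular} if it is injective on realizations and $N$ is a finite iterated extension of motives of the form
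\begin{equation}
\label{eqn:cell}
\Sym^{n_0}V \otimes \Sym^{n_0}V^\vee \otimes \bigotimes_{j=1}^{r}\big(M_{n_j} \otimes \Sym^{n_j}V^\vee\big), \qquad r \le s.
\end{equation}
Such a motive $N$ is geometric and realizes in degree $0$.

\begin{lemma}
\label{lem:cell}
Every morphism from a geometric motive $W$ to $F_s$ factors through a cellular morphism.
\end{lemma}

\begin{proof}
We use induction on $s$, the case $s = -1$ being trivial. The motive $\Gr_s$ is a direct sum of motives \eqref{eqn:cell}. Since $W$ is compact, $W \to \Gr_s$ factors through a finite partial sum $Z$. Let $W'$ be the fiber of $W \to Z$. It is geometric, and there is a map of cofiber sequences from $W' \to W \to Z$ to $F_{s-1} \to F_s \to \Gr_s$.

By induction, $W' \to F_{s-1}$ factors through a cellular morphism $N' \to F_{s-1}$. Let $N$ be the pushout of $N' \leftarrow W' \to W$. Then $W \to F_s$ factors through $N$, and the cofiber sequence $N' \to N \to Z$ maps to $F_{s-1} \to F_s \to \Gr_s$. Both sequences realize to short exact sequences. The two outer maps are injective, so the middle one is as well.
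\end{proof}

\subsection{The case of $\SL_2(\Z)$}

Now take $Y = \M_{1,1}$ over $\Q$, with the base point of Example \ref{ex:tate}.

\begin{lemma}
\label{lem:V}
The motive $V$ is isomorphic to $\Q(0) \oplus \Q(-1)$.
\end{lemma}

\begin{proof}
Let $f_n$ be the pullback of the curve of Example \ref{ex:tate} along $t = z^n$. By \eqref{eqn:psi} and the projection formula for the finite maps $e_n$, the motive $\w K$ is the colimit of the motives $i^\ast j_\ast(f_{n\ast}\one \otimes \Log)$. So it lies in the localizing subcategory generated by Tate twists of the motives $i^\ast j_\ast f_{n\ast}\one$ with $n \ge 3$.

The special fiber of the minimal regular model $\bar f_n$ of $f_n$ is a split polygon of $n$ projective lines. Consider the cofiber sequence
$$
i^!\bar f_{n\ast}\one \longrightarrow i^\ast\bar f_{n\ast}\one \longrightarrow i^\ast j_\ast f_{n\ast}\one.
$$
By proper base change, the middle term is the cohomology of the polygon. The total space is smooth over $\Q$, so by purity the first term is its homology, up to shift and twist. Both are mixed Tate. It follows that the compact object $V$ lies in the thick subcategory generated by the Tate motives.

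That subcategory has a $t$-structure for which realization is exact and conservative \cite{levine:tate,DG}. The realization of $V$ is the limit MHS of the Tate curve at $\partial/\partial q$, which is $\Q(0) \oplus \Q(-1)$ \cite{hain:modular}. So $V$ is an extension of $\Q(-1)$ by $\Q(0)$ whose class lies in the kernel of $\log : \Q^\times \otimes \Q \to \C/2\pi i\Q$. This kernel is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bthm:modular}]
The motive $B$ is a filtered colimit of geometric motives. Hence any finite dimensional subspace of $\cO(\cG_{1,1})$ is in the image of $H^0(\rho_\hodge W)$ for some morphism $W \to B$ with $W$ geometric. By compactness, this morphism factors through some $F_s$. By Lemma \ref{lem:cell}, it factors through a cellular morphism $N \to F_s$. The realization of $N$ contains the given subspace and injects into $\cO(\cG_{1,1})$ by Proposition \ref{prop:filt}.

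The coarse space of $\M_{1,1}$ is $\A^1$, so $M_0 = 0$. By Lemma \ref{lem:V}, each nonzero motive \eqref{eqn:cell} is then a finite sum of Tate twists of a tensor product of motives $M_n$ with $n \ge 1$.
\end{proof}

\begin{remark}
The realization of $M_{10}$ contains the Hodge structure of the weight $12$ cusp form, which has types $(11,0)$ and $(0,11)$. So $B$ is not a colimit of mixed Tate motives.
\end{remark}

\appendix

\section{Hopf algebras and comodules}
\label{sec:hopf}

Let $\mathcal D$ be a symmetric monoidal $\infty$-category. If $B^\bullet$ is a cosimplicial algebra in $\mathcal D$ and $I \subset [m]$ is nonempty, write $B^I$ for its value on the ordered set $I$. A {\em commutative Hopf algebra} in $\mathcal D$ is a group object in the opposite of the category of algebras. By \cite[Prop.~6.1.2.6]{lurie:HTT}, this is a cosimplicial algebra such that $B^0 \simeq \one$ and
$$
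B^I \otimes B^J \longrightarrow B^m
$$
is an equivalence whenever $I \cup J = [m]$ and $I \cap J$ has one element. Its underlying algebra is $B = B^1$. In the homotopy category, $B$ is a commutative Hopf algebra in the usual sense, antipode included.

A {\em $B$-comodule} is a cosimplicial $B^\bullet$-module $M^\bullet$ such that each vertex of $[m]$ induces an equivalence $M^0 \otimes B^m \to M^m$. The two cofaces give the coaction $M^0 \to M^1 \simeq M^0 \otimes B$. Comodules form a symmetric monoidal $\infty$-category, and the functor $M^\bullet \mapsto M^0$ is symmetric monoidal and conservative.

\section{Index of notation}

\noindent
\begin{tabular}{lll}
$p$ & the structure map of the base $Y$ & \S2 \\
$\rho_\hodge,\ \rho_\betti$ & the Hodge and Betti realizations & \S3.2 \\
$\w$ & the fiber functor at the base point & \S3.3 \\
$G,\ \cG$ & the monodromy group and the relative completion & \S4.1 \\
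$\bO$ & the ind-local system with fiber $\cO(\cG)$ & \S4.1 \\
$K,\ \cC$ & the motive $f_\ast\one$ and the category it generates & \S5 \\
$A,\ R$ & a frame algebra and its direct image & \S5.1, \S5.2 \\
$\cP,\ B$ & the motivic path algebra and its fiber & \S5.2 \\
$\Pi$ & the motive of the unipotent fundamental groups of the fibers & \S7 \\
$\sH,\ V$ & the relative $H^1$ of an elliptic curve and its fiber & \S8.1 \\
$M_n$ & the motive of $H^1(Y,\Sym^n R^1f_\ast\Q)$ & \S8.2
\end{tabular}

\end{document}
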